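\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathcal T}
\newcommand{\V}{\mathcal V}
\newcommand{\M}{\mathcal M}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\st}[1]{\medskip\noindent{\bf #1}}
\newcommand{\qed}{\hfill$\square$\medskip}

\begin{document}

\begin{center}
{\Large\bf Multilevel Profiles and Stability of Supersonic\\[2mm]
Collapse for the Zakharov System}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study the stability of supersonic self-similar collapse for the scalar Zakharov system in space dimension 3, for smooth radial data. In the classical profile the Schr\"odinger function occupies only the ground state of the collapsing cavity. We prove that this profile is not asymptotically stable, in any Sobolev norm, and not even up to finite codimension. It belongs to an infinite dimensional family of profiles, labelled by the masses carried by all the bound states of the cavity, and we prove that this family is asymptotically stable up to finite codimension. After adjustment of finitely many parameters, every small perturbation collapses at the self-similar rate and converges to a member of the family which keeps the memory of the initial masses. The codimension is not computed.
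\end{abstract}

\noindent AMS Classification: Primary 35B44. Secondary 35B35, 35Q55, 81Q15.\\
Key words: Zakharov system, Langmuir collapse, stability, adiabatic invariants.

\section{Introduction}

This paper is devoted to the stability of collapse for the Zakharov system
\begin{gather}
i\partial_tu=-\Delta u+nu, \tag{1.1}\\
\partial_t^2n-\Delta n=\Delta|u|^2, \tag{1.2}
\end{gather}
where the space variable runs over $\R^3$, the envelope $u$ is complex and the ion density $n$ is real. We refer to \cite{CCS,Ro,Z} for the physical background.

Formal arguments \cite{Z,ZS} and numerical computations \cite{LPSSW} predict a supersonic collapse: as $t$ increases to some $T$, the function $n$ forms a self-similar cavity of size $(T-t)^{2/3}$, and $u$ follows the ground state of that cavity. The corresponding profiles were constructed by Masselin \cite{Ma}. Blow up solutions were obtained by Glangetas and Merle \cite{GM} in dimension 2 and by Krieger and Schmid \cite{KS} in dimension 4. In dimension 3, Merle \cite{Me} proved blow up in finite or infinite time for radial solutions of negative energy, and Liu \cite{Li} recently obtained finite time. Smooth radial solutions with a self-similar core of size $(T-t)^{2/3}$ were constructed by Yin \cite{Y}. The work of Yin is the closest to the present one.

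The stability of self-similar collapse in dimensions 2 and 3 was posed as an open problem in \cite[Remark 2.3]{CCS}. In dimension 2, Ghoul, Liu and Masmoudi \cite{GLM} proved the asymptotic stability of the solutions of \cite{GM} with small parameter. In dimension 3 the question was left open in \cite[Remark 1.3]{Y} (see the discussion in \cite{GLM}). We shall see that in dimension 3 asymptotic stability fails, and we shall prove a substitute for it in the radial case.

Our starting point is the device by which Ginibre and Velo \cite{GV} treated the Wave-Schr\"odinger system near a singular time: two space derivatives of the Schr\"odinger function are estimated through one time derivative. For the local Cauchy problem for (1.1) (1.2), that device goes back to Ozawa and Tsutsumi \cite{OT}. In a supersonic collapse it has an additional virtue. The cavity is steep in space but slow in time on the scale of the Schr\"odinger equation, so that time derivatives yield bounds which are uniform up to the collapse, whereas space derivatives do not.

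We now describe the method. For $0\le t<T$ we define $\lambda$, $s$, $\varepsilon$, $y$ by
\begin{equation}
\lambda=(T-t)^{2/3}=T^{2/3}e^{-s},\qquad \varepsilon=\lambda^{1/2},\qquad y=x/\lambda, \tag{1.3}
\end{equation}
and we parametrize the solution as
\begin{equation}
u=\lambda^{-3/2}U(s,y),\quad n=\lambda^{-2}N(s,y),\quad
\partial_tn=\tfrac23\lambda^{-7/2}M(s,y). \tag{1.4}
\end{equation}
With $\Lambda=y\cdot\nabla$ and $H_N=-\Delta+N$, we obtain the auxiliary system
\begin{equation}
\left\{\begin{array}{l}
\frac23\,i\varepsilon\,(\partial_s+\Lambda+\frac32)U=H_NU\\[1mm]
(\partial_s+\Lambda+2)N=M\\[1mm]
(\partial_s+\Lambda+\frac72)M=\frac94\Delta(|U|^2+\varepsilon^2N).
\end{array}\right. \tag{1.5}
\end{equation}
Here $\varepsilon=\varepsilon(s)=T^{1/3}e^{-s/2}$. If $N$ is stationary and $U$ is stationary up to a phase, one finds in the limit $\varepsilon\to0$ the equations
\begin{equation}
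H_NP=-\omega P,\qquad (\Lambda+2)(\Lambda+\tfrac72)N=\tfrac94\Delta P^2 . \tag{1.6}
\end{equation}
We call their radial solutions with $0\neq P\in H^2$ one level profiles. We consider a profile $(P,N_*)$ with $P$ positive and decreasing and $14<9P(0)^2<44$, which is the range of the first profile of \cite{Ma}. The profile is a stationary state only for $\varepsilon=0$. Accordingly, by its asymptotic stability we mean that the solution converges to it, up to the symmetries of the problem, whenever the rescaled data are close to it and $\varepsilon(0)$ is small.

The potential $N_*$ behaves as $-\frac32P(0)^2|y|^{-2}$ at infinity. As a consequence, for $N$ near $N_*$, the operator $H_N$ has infinitely many normalized radial bound states $\psi_j(N)$, $j\ge0$. The masses $|\langle\psi_j(N),U\rangle|^2$ are adiabatic invariants, and the interference terms in $|U|^2$ average out. One is thereby led to the multilevel profiles, defined for a sequence $m=(m_j)$ by
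\begin{equation}
(\Lambda+2)(\Lambda+\tfrac72)N=\tfrac94\Delta\rho(N,m),\qquad
\rho(N,m)=\sum_{j\ge0}m_j\,\psi_j(N)^2 . \tag{1.7}
\end{equation}
At a formal level, cavities with several adiabatically populated levels are familiar in plasma physics, notably from the work of Zakharov and Shur \cite{ZS} and of Malkin (see the review \cite{Ro}).

There are three difficulties in justifying that picture. First, in order to solve (1.7) one needs the nondegeneracy of $(P,N_*)$, which is not explicit. We derive it from a comparison argument. Second, the eigenvalues accumulate at the threshold of the continuous spectrum, so that the adiabatic theorem of Kato \cite{Ka} is not uniform in $j$. We compensate the small gaps by the small size of the weakly bound states. Third, the linearized flow might have spectrum on the imaginary axis. We therefore prove the averaging with an error which is a power of $\varepsilon$, so that neutral modes can be treated as unstable ones. The final step uses high regularity to reduce the instabilities to finite dimension, followed by the Brouwer theorem, as for instance in \cite{MRRS}.

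The results are stated precisely in Propositions 3.1, 5.1 and 5.2. Leaving aside the function spaces, they read as follows.

\st{Proposition 1.1.} {\it
(1) For every $m$ close to $m_*=(\|P\|_2^2,0,0,\dots)$ in $\ell^1$, the equation (1.7) has a unique solution $N_m$ close to $N_*$.

(2) Let $T$ be small and let the data for (1.5) be smooth, radial and close to the one level profile. After a small correction of the data in a fixed finite dimensional space, the solution $(u,n)$ blows up at time $T$, and for some $m$ close to $m_*$ and some real phases $\varphi_j$,
$$N(s)\to N_m,\qquad U(s)-\sum_j\sqrt{m_j}\,e^{i\varphi_j(s)}\psi_j(N_m)\to0\qquad(s\to\infty).$$
Each $m_j$ differs from the initial mass of the level $j$ by $O(T^{1/3})$.

(3) The one level profile is not asymptotically stable, even up to finite codimension. Any given finite set of levels is populated in the limit for some data arbitrarily close to it.}

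\medskip
In Section 2 we introduce the function spaces and study the one level profile. In Section 3 we estimate the bound states of the cavity and construct the multilevel profiles. In Section 4 we solve the Cauchy problem for the auxiliary system (Proposition 4.1). In Section 5 we return to $(u,n)$ and derive the asymptotic properties.

\section{Notation and preliminary estimates}

All functions are radial. We write $r=|y|$, $f'=\partial_rf$, $\jp r=(1+r^2)^{1/2}$ and $a\wedge b=\min(a,b)$, and $\|\cdot\|_p$ is the norm in $L^p(\R^3)$. The letters $C$, $c$ denote positive constants which may change from line to line. We set
$$\|f\|_{d,p}=\max_{|\alpha|\le d}\|\jp r^p\partial^\alpha f\|_\infty$$
and we let $X^{d,p}$ be the closure of the radial $C_0^\infty$ functions in that norm. An integer $l\ge5$, depending only on $P$, will be fixed in Lemma 3.4. We define $X=X^{l,3/2}$, and we let $Y\subset X$ be the space of radial $C^l$ functions with $\|f\|_Y=\|f\|_{l,2}<\infty$. The same letters are used for pairs $Z=(N,M)$. Densities are measured by $\|\rho\|_\sharp=\|\rho\|_Y+\|\Delta\rho\|_Y$.

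We shall use the radial Sobolev inequalities
\begin{equation}
\|rf\|_\infty^2\le C\|f\|_2\|\nabla f\|_2,\qquad \|f\|_{d,1}\le C\|f\|_{H^{d+2}} . \tag{2.1}
\end{equation}
If $f\in H^2$ and $(H_N-E)f=g$ with $\|N\|_{d,0}+|E|$ bounded, then interior elliptic estimates on unit balls give
\begin{equation}
\|f\|_{d+1,1}\le C\big(\|rf\|_\infty+\|g\|_{d,1}\big). \tag{2.2}
\end{equation}
They also bound the local H\"older norms of the derivatives of order $d+1$.

For $\beta>0$ let $I_\beta f(y)=\int_0^1\theta^{\beta-1}f(\theta y)\,d\theta$. This operator inverts $\Lambda+\beta$ on functions continuous at the origin, and it is bounded for $\|\cdot\|_{d,p}$ if $\beta>p\ge0$. The equation (1.7) reads $N=\T\rho(N,m)$, where
\begin{equation}
\T\rho=\tfrac94I_2I_{7/2}\Delta\rho . \tag{2.3}
\end{equation}
Since $\Delta\rho=(\Lambda+3)(\rho'/r)$, partial fractions and an integration by parts give
\begin{equation}
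\T\rho=\big(\tfrac32I_2+\tfrac34I_{7/2}\big)(\rho'/r)
=r^{-2}\big(\tfrac94\rho-\tfrac32\rho(0)-\tfrac98I_{3/2}\rho\big). \tag{2.4}
\end{equation}
Using (2.3), and (2.4) to estimate $\T\rho$ for $r\ge1$, we obtain
\begin{equation}
\|\T\rho\|_Y+\|(\Lambda+2)\T\rho\|_Y\le C\|\rho\|_\sharp . \tag{2.5}
\end{equation}
The last two equations of (1.5) without the term containing $\Delta$ generate
\begin{equation}
S_0(s)(N,M)(y)=\big(e^{-2s}N+\tfrac23(e^{-2s}-e^{-7s/2})M,\ e^{-7s/2}M\big)(e^{-s}y). \tag{2.6}
\end{equation}
This semigroup is strongly continuous in each $X^{d,p}$. Its norm is bounded by $C$ in $Y$ and by $Ce^{-s/2}$ in $X$.

The existence of the one level profile is due to Masselin \cite{Ma}. We include a short version of the shooting argument, in order to have the precise properties that we need.

\st{Lemma 2.1.} {\it The system (1.6) has a smooth solution $(P,N_*,\omega)$ with $\omega>0$, $P\in\mathcal S$, $P>0$, $P'<0$ for $r>0$, and $14<b\equiv9P(0)^2<44$.}

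\st{Proof.} For $14\le b\le44$ we set $d=44-b$ and
$$P=\tfrac13\sqrt b\,(1+dp),\qquad \omega=d(b-14)/14,\qquad V\equiv\omega+N=dv .$$
Then (1.6) follows from
\begin{equation}
\Delta p=(1+dp)v,\qquad (D-b)(v+1)=bd\big(p'^2+(2p+dp^2)v\big), \tag{2.7}
\end{equation}
where $D=(2\Lambda+7)(\Lambda+2)$. We impose $p(0)=0$ and $v=-1+\frac49br^2+O(r^4)$, which solves the second equation up to order $r^2$.

We work in the Banach algebra of series $\sum c_jr^{2j}$ with norm $\sum|c_j|r_0^{2j}$, with unknowns $g=\Delta p$ and $v$. We have $\|p\|\le r_0^2\|g\|$ and $\|p'^2\|\le r_0^2\|g\|^2$, and $(D-b)^{-1}$ has norm less than one on series starting with $r^4$. We compute the terms of degree at least 4 of a new $v$ from (2.7), and we take for the new $g$ the sum of the new $v$ and of $dpv$. This map is a contraction on $\{\|g\|,\|v\|\le2\}$ for $r_0$ small, uniformly in $b$. For $r>0$ the system is regular. We obtain a maximal solution depending continuously on $b\in[14,44]$.

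Let $A_+$ be the set of $b$ such that $p'(r)>0$ for some $r$ with $P>0$ on $[0,r]$. Let $A_-$ be the set of $b$ such that $P(r)<0$ for some $r$ with $p'<0$ on $(0,r]$. These sets are disjoint, and they are open since $p''(0)=-1/3$. For $b=44$ we have $p'=-r/3+4br^3/45$, so that $44\in A_+$.

Let $b<44$ and let $(0,r_1)$ be the largest interval where $P>0>P'$. There $N=\T P^2$ is negative and bounded by (2.4), so that the solution extends beyond $r_1$ if $r_1<\infty$. If $P(r_1)=0$, then $P'(r_1)<0$ and $b\in A_-$. Otherwise $P'(r_1)=0$ and $P''(r_1)\ge0$. In that case (2.4) gives at $r_1$
$$\Lambda N=-\big(3I_2+\tfrac{21}8I_{7/2}\big)(2PP'/r)>0 .$$
Thus either $P''(r_1)>0$, or $P''(r_1)=0$ and $P'''(r_1)=(N'P)(r_1)>0$. Hence $b\in A_+$.

For $b=14$ we have $V=N<0$, which excludes $P'(r_1)=0$. Suppose that $r_1=\infty$. Then $r^2N\to-\frac32(P(0)^2-P(\infty)^2)<0$. If $P(\infty)>0$, then $(r^2P')'$ has a negative limit and $P\to-\infty$. If $P(\infty)=0$, then $r^2N\to-7/3<-1/4$ and $P$ oscillates. Both are impossible, so that $14\in A_-$.

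By connectedness some $b\in(14,44)$ lies in neither set, and then $r_1=\infty$. Since $V\to\omega>0$ and $P$ is bounded, $P$ decays exponentially. So do its derivatives, by the equation and (2.4). \qed

We fix such a profile and we set $a=P(0)$, $V=\omega+N_*$, $M_*=(\Lambda+2)N_*$ and $Z_*=(N_*,M_*)$. By (2.4), up to terms which decrease rapidly with all derivatives,
\begin{equation}
N_*=-(b/6)r^{-2}-c_1r^{-7/2},\qquad M_*=\tfrac32c_1r^{-7/2}\qquad(r\ge1). \tag{2.8}
\end{equation}
We next prove the nondegeneracy of the profile at fixed mass. Let
$$\M w=(-\Delta+V)w+2P\,\T(Pw).$$

\st{Lemma 2.2.} {\it Let $w_0\in C^6$ be real, with $w_0$ and $\nabla w_0$ bounded. If $\langle P,w_0\rangle=0$ and $\M w_0$ is a multiple of $P$, then $w_0=0$.}

\st{Proof.} We first show that
\begin{equation}
N_*(r)>N_*(0)\qquad\hbox{for } r>0 . \tag{2.9}
\end{equation}
Expanding (1.6) at the origin, we find $V(0)=-14\omega/(b-14)<0$ and $N_*=N_*(0)+N_2r^2+O(r^4)$, with $(44-b)N_2=\frac49bV(0)^2$. Thus $N_2>0$ and (2.9) holds for small $r$. If $V\ge V(0)$ on $[0,r_1]$, then on $(0,r_1]$ we have $0>P'/r=I_3(VP)>aV(0)/3$. Hence $PP'/r$ exceeds its value at the origin, and $N_*(r_1)>N_*(0)$ by (2.4). This proves (2.9) by continuity.

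Let $Q=-\Lambda P$, which is positive for $r>0$ and vanishes exactly to second order at the origin. Since $P(\beta\,\cdot)$ solves (1.6) with $\omega$ replaced by $\beta^2\omega$, we have $\M Q=2\omega P$. Moreover $\M P=2N_*P$. We choose $\alpha$, $\alpha_1$ so that
$$w\equiv w_0-\alpha P-\alpha_1Q=w_4r^4+O(r^6),$$
and we may assume that $\alpha\ge0$. Since $\M w$ vanishes at the origin,
\begin{equation}
\M w=-2\alpha(N_*-N_*(0))P . \tag{2.10}
\end{equation}
The terms of order $r^2$ give $20(1-b/44)w_4=2\alpha aN_2$.

Suppose that $\alpha>0$. Then $g=w/Q$ satisfies $g(0)=0$ and $g'>0$ for small $r>0$. By (2.4) and (2.10),
$$(r^2Q^2g')'=2r^2PQ\big(\omega g+\alpha(N_*-N_*(0))\big)
+\tfrac94PQ\big(g\,I_{3/2}(PQ)-I_{3/2}(PQg)\big).$$
The right hand side is positive as long as $g$ is increasing. Therefore $r^2Q^2g'$ is positive and increasing on $(0,\infty)$. This is absurd, since it equals $r^2(Qw'-Q'w)$, which tends to zero at infinity.

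Thus $\alpha=0$ and $\Delta w=Vw+\frac92PI_2I_{7/2}\Delta(Pw)$. The quantity $A=\sup_{r\le r_0}r^{-2}|\Delta w|$ is finite and satisfies $A\le(b/44+Cr_0^2)A$. Hence $w$ vanishes near the origin, and then everywhere by uniqueness for the differential system satisfied by $(w,\T(Pw))$. Finally $w_0=\alpha_1Q$, and $\alpha_1=0$ because $\langle P,Q\rangle>0$. \qed

\section{Bound states and multilevel profiles}

In this section we study $H_N$ on radial functions, for real $N$ in the ball
$$\V=\{N:\ \|N-N_*\|_Y\le\delta_0\},$$
where $\delta_0\le1/20$ is small and fixed. All estimates are uniform for $N\in\V$. The geometric accumulation of eigenvalues for potentials with an inverse square tail is classical \cite{KiS}. We need in addition almost sharp bounds on the gaps and on the eigenfunctions.

\st{Lemma 3.1.} {\it (1) If $R>0$ and $f$ has spectral support in $[-R^{-2},R^{-2}]$, then
\begin{equation}
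|rf(r)|\le C\jp R^{1/10}R^{-1}(\jp r\wedge R)^{1/2}\|f\|_2 . \tag{3.1}
\end{equation}
In particular zero is not an eigenvalue of $H_N$.

(2) The negative spectrum consists of simple eigenvalues $E_j=-R_j^{-2}$, $j\ge0$, with
\begin{equation}
ce^{cj}\le R_j\le Ce^{Cj},\qquad
{\rm dist}\big(E_j,\ {\rm Sp}(H_N)\setminus\{E_j\}\big)\ge cR_j^{-21/10}. \tag{3.2}
\end{equation}

(3) If $R\ge1$ and $f$ has spectral support in $[R^{-2},R^2]$, then for all $r$}
\begin{equation}
\int_{\R}|r(e^{-i\sigma H_N}f)(r)|^2d\sigma\le CR^C\|f\|_2^2 . \tag{3.3}
\end{equation}

\st{Proof.} We pass to $v=rf$ and to the operator $-\partial_r^2+N$ on the half line with the Dirichlet condition. In this proof, norms of $v$ are taken in $L^2(dr)$.

Let $-v''+(N-E)v=F$ and $[v]=\jp r^{-1/2}|v|+\jp r^{1/2}|v'|$. We claim that if $R\ge1$ and $|E|R^2$ is bounded, then
\begin{equation}
[v](r)\le CR^{1/10}\big([v](r_1)+R\|F\|\big)\qquad\hbox{for } 0\le r,r_1\le R . \tag{3.4}
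\end{equation}
By (2.8) there is a fixed $r_0$ such that $|r^2N+b/6|\le1/10$ for $r\ge r_0$. Let $\beta^2=b/6-1/4>1$ and $v=r^{1/2}w(\xi)$ with $\xi=\ln r$. Then
$$\partial_\xi^2w+\beta^2w=(r^2N+b/6-Er^2)w-r^{3/2}F .$$
For $r\ge r_0$, the function $G=(|\partial_\xi w|^2+\beta^2|w|^2)^{1/2}$ is comparable with $[v]$ and satisfies $|\partial_\xi G|\le(1/10+|E|r^2)G+r^{3/2}|F|$. The Gronwall inequality, applied there and on the fixed interval $[0,r_0]$, yields (3.4).

\underline{Part (1)}. Let $\|v\|=1$. For $R\le1$ the result follows from $\|v'\|\le C/R$. For $R\ge1$ we have $\|v''\|_{L^2(R,\infty)}\le CR^{-2}$, so that $|v|+R|v'|\le CR^{-1/2}$ for $r\ge R$. Thus $[v](R)\le C/R$, and we apply (3.4) with $E=0$ and $\|F\|\le R^{-2}$.

\underline{Part (2)}. Since $b/6-1/10$ exceeds the Hardy constant $1/4$, the form $\int v'^2-(b/6-1/10)v^2/r^2$ is negative on some function supported in an interval $(r_0,Ar_0)$. Its dilates by $1,A,\dots,A^j$ and the minimax principle give $E_j\le-cA^{-2j}$. Conversely the eigenfunction of index $j$ has $j$ zeros, all in $r\le CR_j$. By Sturm comparison, the zero following a zero $r$ is at distance at least $c\jp r$. Hence $j\le C\ln(2+R_j)$, and clearly $R_j\ge c$.

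Let now another eigenvalue lie at distance $\mu$ from $E_j$. Some normalized combination $v$ of the two eigenfunctions has $v(0)=v'(0)=0$, and it solves the equation with $E=E_j$ and $\|F\|\le\mu$. Take $R=AR_j\ge1$, with $A$ so large that $|N|\le|E_j|/2$ for $r\ge R/2$. By (3.4), $\|v\|_{L^2(0,R)}\le CR^{21/10}\mu$. We multiply the equation by $\chi^2v$, where $\chi$ is a cut off vanishing for $r\le R/2$ and equal to one for $r\ge R$, and we obtain
$$\tfrac12|E_j|\,\|\chi v\|^2\le\mu+CR^{-2}\|v\|^2_{L^2(0,R)} .$$
Since $\|v\|=1$, these two estimates imply $R^{21/10}\mu\ge c$.

\underline{Part (3)}. Let $v$ have spectral support in an interval $I\subset[R^{-2},R^2]$ and let $E\in I$, so that $\|F\|\le|I|\,\|v\|$. With $W=E+\jp r^{-2}$, the function $G=|v'|^2+W|v|^2$ satisfies
$$|G'|\le C\jp r^{-2}W^{-1/2}G+2|Fv'|,\qquad \int_0^\infty\jp r^{-2}W^{-1/2}dr\le C\ln(2R).$$
Integrating from infinity, we get $\sup|v|^2\le CR^C|I|\,\|v\|^2$. Therefore the vector which represents $v\mapsto v(r)$ on the spectral subspace of $[R^{-2},R^2]$ has a spectral measure with density at most $CR^C$. The Plancherel theorem yields (3.3). \qed

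We normalize $\psi_j=\psi_j(N)$ by $\|\psi_j\|_2=1$ and $\psi_j(0)>0$. By perturbation theory, $(E_j,\psi_j)$ is a smooth function of $N\in L^\infty$ with values in $\R\times H^2$. We have $\psi_j=(1-\Delta)^{-1}(1+E_j-N)\psi_j$, and $(1-\Delta)^{-1}$ maps $X^{d,1}$ into $X^{d+1,1}$. Hence $\psi_j$ is also a smooth function of $N\in X$ with values in $X^{l+1,1}$.

We denote by $B$ the derivative of $\rho(\cdot,m_*)$ at $N_*$. It is bounded from $X$ to the norm $\|\cdot\|_\sharp$, and
\begin{equation}
B\nu=2Pw,\qquad (-\Delta+V)w=(\bar\nu-\nu)P,\qquad \langle P,w\rangle=0, \tag{3.5}
\end{equation}
where $\bar\nu=\|P\|_2^{-2}\int\nu P^2$. For sequences we use the $\ell^1$ norm $|m|_1$ and the weaker norm $|m|_w=\sum e^{-c_0j}|m_j|$, with $c_0>0$ small and fixed.

\st{Lemma 3.2.} {\it For $N,N_1\in\V$ and $m\in\ell^1$,}
\begin{equation}
\|\rho(N,m)\|_\sharp\le C|m|_w, \tag{3.6}
\end{equation}
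\begin{multline}
\|\rho(N,m)-\rho(N_1,m)-B(N-N_1)\|_\sharp\\
\le C\big(\|N-N_*\|_X+\|N_1-N_*\|_X+|m-m_*|_1\big)\|N-N_1\|_X . \tag{3.7}
\end{multline}

\st{Proof.} Let $\dot\psi_j$ be the derivative of $\psi_j$ in the direction $\nu\in X$. We show that
\begin{equation}
\|\psi_j\|_{l+1,1}\le CR_j^{-2/5},\qquad \|\dot\psi_j\|_{l+1,1}\le CR_j^{2/5}\|\nu\|_X . \tag{3.8}
\end{equation}
The first estimate follows from (3.1) and (2.2). For the second one, $-\dot\psi_j$ is the image of $\nu\psi_j$ by the reduced resolvent at $E_j$. By (3.1),
$$J\equiv\int_0^\infty(\jp r\wedge R_j)^{1/2}|r\nu\psi_j|\,dr
\le CR_j^{-9/10}\|\nu\|_X\int_0^\infty\frac{\jp r\wedge R_j}{\jp r^{3/2}}\,dr\le CR_j^{-2/5}\|\nu\|_X .$$
We split the spectrum with $E_j$ removed into the part $|E|\le R^{-2}$ with $R=R_j/2$, and the shells $R^{-2}/4<|E|\le R^{-2}$ with $R=R_j/4,R_j/8,\dots$. On each part the resolvent has norm at most $CR^2R_j^{1/10}$, by (3.2). By (3.1) and its dual, the contribution of that part to $\|r\dot\psi_j\|_\infty$ is at most
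$$C\,\big(R_j^{1/10}R^{-1/2}\big)\big(R^2R_j^{1/10}\big)\big(R_j^{1/10}R^{-1}J\big)=CR^{1/2}R_j^{3/10}J .$$
The sum over $R$ is at most $CR_j^{2/5}\|\nu\|_X$. We conclude by (2.2), since $(H_N-E_j)\dot\psi_j=(\dot E_j-\nu)\psi_j$ and $|\dot E_j|\le\|\nu\|_\infty$.

Now $\Delta\psi_j^2=2|\nabla\psi_j|^2+2(N-E_j)\psi_j^2$. Hence $\|\psi_j^2\|_\sharp\le CR_j^{-4/5}$, which gives (3.6). Furthermore the two powers of $R_j$ in (3.8) cancel, so that $\psi_j^2$ is Lipschitz on $\V$ from $\|\cdot\|_X$ to $\|\cdot\|_\sharp$, uniformly in $j$. This controls the contribution of $m-m_*$ to (3.7). That of $m_*$ is given by the Taylor formula for $\psi_0^2$, for $\delta_0$ small. \qed

The next lemma explains why the density $\rho(N,m)$ appears.

\st{Lemma 3.3.} {\it Let $N\in\V$, $f\in H^2$ and $m_j=|\langle\psi_j,f\rangle|^2$. Then for $\Theta\ge1$}
\begin{equation}
\Big\|r^2\Big(\Theta^{-1}\int_0^\Theta|e^{-i\sigma H_N}f|^2d\sigma-\rho(N,m)\Big)\Big\|_\infty
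\le C\Theta^{-c}\|f\|_{H^2}^2 . \tag{3.9}
\end{equation}

\st{Proof.} Let $\|f\|_{H^2}=1$ and $R\ge1$. All spectral components of $e^{-i\sigma H_N}f$ are bounded in the norm $\|r\cdot\|_\infty$ by (2.1). Those with $|E|\le R^{-2}$ and with $E>R^2$ are $O(R^{-2/5})$ in that norm, by (3.1) and (2.1) respectively. Removing them from $f$ changes both terms in (3.9) by $O(R^{-2/5})$.

What remains is the sum of at most $C\ln(2R)$ eigenfunctions and of a function to which (3.3) applies. The diagonal terms of the eigenfunctions give $\rho$. Their cross terms have averages $O(R^C\Theta^{-1})$ by (3.2). The other terms have averages $O(R^C\Theta^{-1/2})$ by (3.3) and the Schwarz inequality. We take for $R$ a small power of $\Theta$. \qed

We now turn to the linearized flow. Let $K=\frac94\Delta B$, let $L_0$ be the generator of $S_0$ in $X$, and let
$$L(N,M)=L_0(N,M)+(0,KN),\qquad S(s)=e^{sL}.$$
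We use two general facts.

(a) Let an operator $S$ satisfy $\|S^qz\|\le C\theta^q\|z\|+C_q\|z\|'$ for all integers $q\ge1$, where the unit ball is precompact for the norm $\|\cdot\|'$. Then its essential spectral radius is at most $\theta$ \cite{He}.

(b) The essential growth bound of a strongly continuous semigroup is unchanged by a compact perturbation of the generator. To the right of that bound, the spectrum of the generator consists of eigenvalues \cite[IV.2.11, IV.2.12]{EN}.

\st{Lemma 3.4.} {\it For $l$ large enough, $S(1)$ has essential spectral radius at most $e^{-1/2}$ in $X$, and $L$ has a bounded inverse.}

\st{Proof.} By (3.5),
$$K\nu=\tfrac92P^2\nu+\tfrac92\big(2VPw+2\nabla P\cdot\nabla w-\bar\nu P^2\big).$$
The last term is a compact operator in $X$, by (2.2), the H\"older estimate stated with it, and the decay of $P$. By (b) we may omit it. The resulting semigroup is found by integration along rays and has the form
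$$z\mapsto S_0(s)z+G(s,y)\,z(e^{-s}y).$$
Here the matrix $G(s,\cdot)$ belongs to $\mathcal S$ and $|G|\le Ce^{C_*s}$, with $C_*$ depending only on $a$. The norm of this function in $X$ is at most
$$C\big(e^{-s/2}+e^{(C_*+3/2-l)s}\big)\|z\|_X+C(s)\|z\|_{l-1,0}.$$
We fix $l\ge5$ with $l\ge C_*+2$ and we apply (a).

By (b), it remains to show that $L$ is injective. We have $-L_0^{-1}(0,g)=(I_2I_{7/2}g,I_{7/2}g)$. If $Lz=0$, the first component $\nu$ of $z$ therefore satisfies $\nu=\T B\nu$. The function $w$ in (3.5) then satisfies $\M w=\bar\nu P$. By Lemma 2.2, $w=0$, and hence $z=0$. \qed

We can now construct the multilevel profiles.

\st{Proposition 3.1.} {\it There exists $\eta_1>0$ such that for $|m-m_*|_1\le\eta_1$ the equation (1.7) has a unique solution $N_m$ in a fixed neighborhood of $N_*$ in $Y$. The pair $Z_m=(N_m,M_m)$, with $M_m=(\Lambda+2)N_m$, satisfies $Z_{m_*}=Z_*$ and}
\begin{equation}
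\|Z_m-Z_{\tilde m}\|_Y\le C|m-\tilde m|_w . \tag{3.10}
\end{equation}

\st{Proof.} The operator $1-\T B$ is injective in $X$, as we just saw. It is also onto: the equation $(1-\T B)\nu=g$ is solved by $\nu=g+\nu_1$, where $\nu_1$ is the first component of $-L^{-1}(0,Kg)$. Since $\T B$ maps $X$ into $Y$ by (2.5), $1-\T B$ is also invertible in $Y$. For $N=N_*+\nu$, the equation (1.7) becomes
$$\nu=(1-\T B)^{-1}\T\big(\rho(N_*+\nu,m)-P^2-B\nu\big).$$
By (2.5) and Lemma 3.2, the right hand side is a contraction on a small ball of $Y$ and is Lipschitz in $m$ for $|\cdot|_w$. The estimate of $M_m$ follows from (2.5) again. \qed

\section{Cauchy problem for the auxiliary system}

In this section we solve (1.5) for all $s\ge0$. We use the following known result \cite{BC,GTV,OT}. For each integer $k\ge0$, the system (1.1) (1.2) is locally well posed for $(u,n,\partial_tn)\in H^{k+2}\oplus H^{k+1}\oplus H^k$, with continuous dependence on the data. Regularity is preserved, and the solution continues as long as its norm with $k=0$ stays bounded.

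Let $\mathcal H$ be the space of radial triples $h=(h_0,h_1,h_2)$, with $h_1$, $h_2$ real, such that $h_0$, $\jp rh_1$, $\jp rh_2$ belong to all Sobolev spaces. We set
$$|h|=\|h_0\|_{H^{k+2}}+\|\jp rh_1\|_{H^{k+2}}+\|\jp rh_2\|_{H^{k+2}},$$
where the even integer $k\ge l+4$ is fixed in Lemma 4.1. We consider the data
\begin{equation}
U(0)=P+h_0,\qquad Z(0)=Z_*+(h_1,h_2). \tag{4.1}
\end{equation}
They have finite energy, since $M(0)\in\dot H^{-1}$ by (2.8) and the Hardy inequality. In Lemmas 4.1--4.4 we assume that $|h|\le1$, that $T$ is less than a small fixed constant, and that
\begin{equation}
\|Z(s)-Z_*\|_Y\le\delta_0/2 \tag{4.2}
\end{equation}
on an interval starting at $s=0$. The constants do not depend on $h$, on $T$ or on that interval. We first derive uniform bounds, by the use of the time derivative as in \cite{GV}.

\st{Lemma 4.1.} {\it For $k$ large enough,
\begin{equation}
\|U\|_{H^{k+2}}+\|Z\|_{H^k}+\|\Delta N\|_Y\le C . \tag{4.3}
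\end{equation}
All higher Sobolev norms of $(U,Z)$ are also bounded, by constants depending on $h$. In particular the solution continues as long as (4.2) holds.}

\st{Proof.} Let $H=-\Delta+n$. The function $Hu=i\partial_tu$ satisfies $i\partial_tHu=H(Hu)+i(\partial_tn)u$. The $L^2$ estimate for that equation becomes after rescaling
\begin{equation}
(\partial_s+2)\|H_NU\|_2\le\|M\|_\infty\|U\|_2 , \tag{4.4}
\end{equation}
in which $\varepsilon$ does not appear. Since $\|U\|_2$ is conserved, we obtain $\|U\|_{H^2}+\|U\|_\infty\le C_0$, with $C_0$ independent of $k$. By (4.2), $Z$ is bounded in $L^2\cap L^\infty$. We define
\begin{gather*}
y_1=\|H_N^{k/2+1}U\|_2,\qquad y_2=\|\Delta^{k/2}N\|_2,\\
y_3=\big(\|\Delta^{k/2}M\|_2^2+\tfrac94\varepsilon^2\|\nabla\Delta^{k/2}N\|_2^2\big)^{1/2},\qquad
A=1+\|U\|_{H^{k+2}}+\|Z\|_{H^k}.
\end{gather*}
The same $L^2$ estimate and the energy estimate for (1.2) give
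\begin{align*}
(\partial_s+k+2)y_1&\le\Big\|\sum_{p=0}^{k/2}H_N^pMH_N^{k/2-p}U\Big\|_2,\\
(\partial_s+k+\tfrac12)y_2&\le y_3,\qquad\quad
(\partial_s+k+2)y_3\le\tfrac94\|\Delta^{k/2+1}|U|^2\|_2 .
\end{align*}
We claim that, up to errors $O(A^{1-1/(3k)})$ in $L^2$,
\begin{align*}
H_N^{k/2+1}U&\simeq(-\Delta)^{k/2+1}U+U(-\Delta)^{k/2}N,\\
\sum_pH_N^pMH_N^{k/2-p}U&\simeq U(-\Delta)^{k/2}M,\qquad
\Delta^{k/2+1}|U|^2\simeq2\,{\rm Re}\,\bar U\Delta^{k/2+1}U .
\end{align*}
We use the Moser inequality
$$\Big\|\prod_p\partial^{\alpha_p}f_p\Big\|_2\le C\sum_p\|f_p\|_{H^d}\prod_{q\ne p}\|f_q\|_\infty,\qquad d=\sum_p|\alpha_p| .$$
In the first two expressions, the products of three or more factors have $d\le k-2$ and are $O(A^{1-2/k})$ by interpolation. The remaining error terms contain a derivative of $U$, and are bounded by $C\|\nabla U\|_\infty\|Z\|_{H^{k-1}}+C\|U\|_{H^k}$. In the third expression the error is bounded by $C\|\nabla U\|_\infty\|U\|_{H^{k+1}}$. The claim follows from
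$$\|\nabla U\|_\infty\le C\|U\|_{H^{8/3}}\le CA^{2/(3k)},\qquad \|Z\|_{H^{k-1}}+\|U\|_{H^{k+1}}\le CA^{1-1/k}.$$
Therefore $y_0=y_1+y_2+y_3$ satisfies $A\le C(1+y_0)$ and
$$\partial_sy_0\le-(k-C_1)y_0+C(1+y_0)^{1-1/(3k)},$$
where $C_1$ depends only on $C_0$. This bounds $y_0$ for every even $k>C_1$.

It remains to estimate $\Delta N$. Let $v=\partial^\alpha\Delta n$ with $|\alpha|\le l$, and let $d=|\alpha|+2$. By (2.1),
$$|(\partial_t^2-\Delta)v|\le C\lambda^{-3-d}(\lambda+|x|)^{-2},$$
and at $t=0$ we have $|v|+T|\nabla v|+T|\partial_tv|\le C\lambda^{-d}(\lambda+|x|)^{-2}$. In the Kirchhoff formula for $v(t,x)$, the sphere at time $t'$ has radius $t-t'\le\lambda(t')^{3/2}\le\lambda(t')/2$. Hence
$$(\lambda(t)+|x|)^2|v(t,x)|\le C\lambda(0)^{-d}+C\int_0^t\lambda(t')^{-3/2-d}dt'\le C\lambda(t)^{-d},$$
which is the required estimate. \qed

\st{Remark 4.1.} By (2.1), (2.8) and the Kirchhoff formula, $\Delta|U|^2$ and $\Delta N$ are continuous functions of $(s,h)$ with values in $X^{l,2}$, wherever the solution exists. By the Duhamel formula with $S_0$, so is $Z-Z_*$.

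\medskip
We next consider the masses $m_j(s)=|\langle\psi_j(N(s)),U(s)\rangle|^2$. The following lemma is the argument of \cite{Ka}, with the dependence on $j$ made explicit.

\st{Lemma 4.2.} {\it For $s\le s_1$,}
\begin{gather}
|m_j(s_1)-m_j(s)|\le Ce^{Cj}\varepsilon(s),\qquad |m(s_1)-m(s)|_w\le C\varepsilon(s)^c, \tag{4.5}\\
|m(s)-m_*|_1\le C\big(\|h_0\|_2+|h|^2+T^{1/3}\big). \tag{4.6}
\end{gather}

\st{Proof.} We use the original variables and denote $\partial_t$ by a dot. Let $\pi$ and $G$ be the eigenprojection and the reduced resolvent of $H=-\Delta+n$ for the level $j$, so that $m_j=\langle u,\pi u\rangle$. By (1.2), (3.2) and (4.3),
$$\|G\|\le Ce^{Cj}\lambda^2,\qquad \|\partial_t^pn\|_\infty\le C\lambda^{-2}(T-t)^{-p}\quad(p=1,2).$$
Moreover $\dot\pi=-G\dot n\pi-\pi\dot nG$ and $\|\dot G\|\le C\|G\|^2\|\dot n\|_\infty$. The operator $J=i(G^2\dot n\pi-\pi\dot nG^2)$ satisfies $i[H,J]=\dot\pi$, so that
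$$\partial_t\langle u,(\pi-J)u\rangle=-\langle u,\dot Ju\rangle,\qquad
\|J\|+(T-t)\|\dot J\|\le Ce^{Cj}(T-t)^{1/3}.$$
Integration gives the first estimate in (4.5). Since $m_j$ is bounded, its right hand side may be raised to any power in $(0,1]$, and a small power gives the second estimate.

Finally $\|U\|_2^2-m_0(0)$ is the squared distance from $U(0)$ to the line spanned by $\psi_0(N(0))$, and is therefore $O(|h|^2)$. We obtain (4.6) from (4.5) with $j=0$ and from $\sum_{j\ge1}m_j\le\|U\|_2^2-m_0$. \qed

We now show that $g(s)=|U(s)|^2-\rho(N(s),m(s))$ is small on the average.

\st{Lemma 4.3.} {\it For $s_0\le s_1\le s_0+1$, $\chi\in C^1([s_0,s_1])$ and all $y$,}
\begin{equation}
|y|^2\Big|\int_{s_0}^{s_1}\chi(s)\,g(s,e^{s-s_1}y)\,ds\Big|\le C\|\chi\|_{C^1}\,\varepsilon(s_0)^c . \tag{4.7}
\end{equation}

\st{Proof.} Fix a time $t_2$, with corresponding values $s_2$, $\lambda_2$, $\varepsilon_2$. For $0\le\sigma\le\Theta=\varepsilon_2^{-1/4}$, let
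$$\tilde U(\sigma,y)=\lambda_2^{3/2}u(t_2+\lambda_2^2\sigma,\lambda_2y),\qquad
\tilde N(\sigma,y)=\lambda_2^2\,n(t_2+\lambda_2^2\sigma,\lambda_2y).$$
Then $i\partial_\sigma\tilde U=H_{\tilde N}\tilde U$, and $\|\partial_\sigma\tilde N\|_Y\le C\varepsilon_2$ by (4.2). In particular $\tilde N\in\V$. The Duhamel formula and (2.1) give
$$\big\|r\big(\tilde U-\exp(-i\sigma H_{N(s_2)})U(s_2)\big)\big\|_\infty\le C(\varepsilon_2\Theta^2)^{1/2}.$$
By Lemmas 3.2 and 4.2, $\rho(\tilde N,m(s))-\rho(N(s_2),m(s_2))$ is $O(\varepsilon_2^c)$ in $Y$. By scaling,
$$|\tilde U|^2-\rho(\tilde N,m(s))=e^{3(s-s_2)}g(s,e^{s-s_2}y).$$
By Lemma 3.3, the average of that function over $0\le\sigma\le\Theta$ is therefore at most $C\varepsilon_2^c|y|^{-2}$ in absolute value.

Such a window has length comparable with $\varepsilon_2^{3/4}$ in the variable $s$. We cover $[s_0,s_1]$ by consecutive windows and one shorter interval. Since $r^2g$ is bounded, the last interval contributes $O(\|\chi\|_{C^1}\varepsilon(s_0)^{3/4})$ to (4.7). The same holds for the total error made by freezing $\chi$, $e^{3(s-s_2)}$ and $ds/d\sigma$ on each window. Summing over the windows yields (4.7). \qed

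We can now compare the evolution with the linearized one over unit intervals. For an integer $q\ge0$ and $q\le s\le q+1$ we define
$$\zeta_q(s)=Z(s)-Z_{m(q)},\qquad z_q=\zeta_q(q),\qquad e_q=z_{q+1}-S(1)z_q .$$

\st{Lemma 4.4.} {\it There exist $\gamma\in(0,1]$ and $C$ with the following property. Let $0<\delta\le\eta_1\wedge(\delta_0/4)$ and $q\le s\le q+1$, and assume that $\|Z-Z_*\|_Y\le2\delta$ and $|m(\cdot)-m_*|_1\le\delta$ on $[0,s]$. Then
\begin{gather}
\|\zeta_q(s)\|_X\le C\big(\|z_q\|_X+\varepsilon(q)^\gamma\big), \tag{4.8}\\
\|\zeta_q(s)\|_Y\le C\|z_0\|_Y+C\sum_{p\le q}\big(\|z_p\|_X+\varepsilon(p)^\gamma\big), \tag{4.9}
\end{gather}
and, if $s=q+1$,}
\begin{equation}
\|e_q\|_X\le C\big(\delta\|z_q\|_X+\varepsilon(q)^\gamma\big). \tag{4.10}
\end{equation}

\st{Proof.} Let $\nu=N-N_{m(q)}$. By (1.5) and (1.7),
\begin{equation}
\zeta_q(s)=S_0(s-q)z_q+\int_q^sS_0(s-s')\big(0,K\nu+G_1+G_2\big)(s')\,ds', \tag{4.11}
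\end{equation}
where
\begin{align*}
G_1&=\tfrac94\Delta\big(\rho(N,m(q))-\rho(N_{m(q)},m(q))-B\nu\big),\\
G_2&=\tfrac94\Delta\big(g+\rho(N,m(s')-m(q))+\varepsilon^2N\big).
\end{align*}
We have $\|K\nu\|_Y\le C\|\nu\|_X$, and $\|G_1\|_Y\le C\delta\|\nu\|_X$ by (3.7) (3.10).

We claim that the contribution of $G_2$ to (4.11) is $O(\varepsilon(q)^\gamma)$ in $Y$. For the last two terms this follows from (3.6), (4.5) and (4.3). By (2.6), each component of the contribution of $g$ has the form $\Delta\Gamma$, where $\Gamma$ is an integral as in (4.7). Thus $\|r^2\Gamma\|_\infty\le C\varepsilon(q)^c$. On the other hand $\|g\|_{l+3,2}\le C$ by (2.1), (2.2) and (4.3), and the same bound holds for $\Gamma$. Interpolating between $L^1$ and $C^{l+3}$ on unit balls, we obtain $\|\Gamma\|_{l+2,2}\le C\varepsilon(q)^\gamma$ for some $\gamma>0$. We take $\gamma$ not larger than the exponent in (4.5).

The Gronwall inequality now gives (4.8). Applied to $\zeta_q(s)-S(s-q)z_q$, it gives (4.10), because
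\begin{equation}
\|z_{q+1}-\zeta_q(q+1)\|_Y\le C\varepsilon(q)^\gamma \tag{4.12}
\end{equation}
by (3.10) (4.5). Finally the integral in (4.11) is bounded in $Y$ by the right hand side of (4.8). Iterating (4.11) (4.12) and using the uniform boundedness of $S_0$ in $Y$, we obtain (4.9). \qed

By Lemma 3.4 we can fix $\kappa\in(0,\gamma/3)$ such that $S\equiv S(1)$ has no spectrum of modulus $e^{-\kappa}$. The spectral projection $\Pi$ on the part of larger modulus is real and has finite rank, and for some $\kappa_1>0$
\begin{equation}
\|S^q(1-\Pi)\|\le Ce^{-(\kappa+\kappa_1)q},\qquad \|S^{-q}\Pi\|\le Ce^{(\kappa-\kappa_1)q}. \tag{4.13}
\end{equation}
By density there is a finite dimensional space $F$ of pairs of real radial $C_0^\infty$ functions which $\Pi$ maps bijectively onto its range. We identify $f\in F$ with $(0,f)\in\mathcal H$. The main result of this section is the following.

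\st{Proposition 4.1.} {\it There exist $\eta_0>0$ and $C$ with the following property. Let $h\in\mathcal H$ and $T>0$ satisfy $\eta\equiv|h|+T^\kappa\le\eta_0$. Then there exists $f\in F$ with $|f|\le C\eta$ such that the solution of (1.5) with data (4.1), where $h$ is replaced by $h+f$, exists for all $s\ge0$ and satisfies}
\begin{equation}
\|Z(s)-Z_*\|_Y\le C\eta,\qquad \|z_q\|_X\le C\eta e^{-\kappa q}. \tag{4.14}
\end{equation}

\st{Proof.} The constants below do not depend on $\delta$. We shall choose first $\delta$ and then $\eta_0$. We consider $f$ in a ball $|f|\le2C_2\eta$, with $C_2$ defined in (4.17). For $\eta_0$ small, (4.6) gives
$$|m(s)-m_*|_1\le C(\eta+|f|^2)\le\delta$$
as long as (4.2) holds. By (3.10),
\begin{equation}
\|z_0-f\|_Y\le C(\eta+|f|^2). \tag{4.15}
\end{equation}

If the solution exists and satisfies $\|Z-Z_*\|_Y<2\delta$ on $[0,q+1]$, we set
$$\theta_q=\max\Big\{\delta^{-1}\sup_{s\le q+1}\|Z(s)-Z_*\|_Y,\ \ \delta\eta^{-1}\max_{p\le q}e^{\kappa p}\|z_p\|_X\Big\}$$
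and $\tilde e_q=\chi(\theta_q)e_q$. Here $\chi$ is continuous with values in $[0,1]$, equal to one on $[0,1]$ and to zero on $[2,\infty)$. In all other cases we set $\tilde e_q=0$. Since $\varepsilon(q)^\gamma\le\eta e^{-\kappa q}$, it follows from (4.10) that always
\begin{equation}
\|\tilde e_q\|_X\le C\eta e^{-\kappa q}. \tag{4.16}
\end{equation}

Each $\tilde e_q$ is a continuous function of $f$. In the first case this follows from Remark 4.1, from the continuity of the masses in the norm $|\cdot|_w$ and from (3.10). In the other cases, by Lemma 4.1, $\|Z-Z_*\|_Y$ reaches $2\delta$ at some time $s\le q+1$ in the interval of existence. The cut off factor then tends to zero along any sequence converging to $f$, again by Remark 4.1.

We define the continuous map
$$\Psi(f)=f-(\Pi|_F)^{-1}\Big(\Pi z_0+\sum_{q\ge0}S^{-q-1}\Pi\tilde e_q\Big).$$
By (4.13), (4.15) and (4.16),
\begin{equation}
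|\Psi(f)|\le C_2(\eta+|f|^2). \tag{4.17}
\end{equation}
For $\eta_0$ small, $\Psi$ maps the ball into itself and has a fixed point by the Brouwer theorem. For that $f$, define $\tilde z_0=z_0$ and $\tilde z_{q+1}=S\tilde z_q+\tilde e_q$. Then
$$\tilde z_q=S^q(1-\Pi)z_0+\sum_{p<q}S^{q-1-p}(1-\Pi)\tilde e_p-\sum_{p\ge q}S^{q-1-p}\Pi\tilde e_p ,$$
so that $\|\tilde z_q\|_X\le C_3\eta e^{-\kappa q}$. We now fix $\delta\le1/C_3$, in the range allowed by Lemma 4.4.

It remains to show by induction that $\theta_q$ is defined and at most one. Assume this for all indices less than $q$. Then $z_p=\tilde z_p$ for $p\le q$, so that the second entry in $\theta_q$ is at most one. For $s\in[q,q+1]$, as long as $\|Z-Z_*\|_Y\le2\delta$, the estimates (4.9), (4.15) and (3.10) give $\|Z(s)-Z_*\|_Y\le C\eta$. This is less than $\delta$ for $\eta_0$ small. By Lemma 4.1 and Remark 4.1, the solution exists and satisfies that bound up to $s=q+1$. Thus $\theta_q\le1$, and (4.14) follows. \qed

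\section{Collapse and asymptotics for $(u,n)$}

We now collect the consequences of Proposition 4.1 for the original system. In particular we determine the behaviour of $u$, which has so far been controlled only on the average.

\st{Proposition 5.1.} {\it Let $(P,N_*)$ be any profile with the properties of Lemma 2.1. There exist integers $k$, $l$, positive numbers $\kappa$, $\eta_0$, $C$ and a finite dimensional space $F$ of pairs of radial $C_0^\infty$ functions such that the following holds. Let $h\in\mathcal H$ and $T>0$ satisfy $\eta=|h|+T^\kappa\le\eta_0$. Then for some $f\in F$ with $|f|\le C\eta$, the data defined by (1.4) and
$$U(0)=P+h_0,\qquad Z(0)=Z_*+(h_1,h_2)+f$$
generate a smooth finite energy solution $(u,n)$ of (1.1) (1.2) on $[0,T)$, with the following properties.

(1) The limits $m_j=\lim_{s\to\infty}m_j(s)$ exist and satisfy
\begin{equation}
|m-m_*|_1\le C\eta,\qquad |m_j-m_j(0)|\le Ce^{Cj}T^{1/3}. \tag{5.1}
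\end{equation}

(2) For all $s\ge0$,
\begin{equation}
\|Z(s)-Z_*\|_Y\le C\eta,\qquad \|Z(s)-Z_m\|_X\le C\eta e^{-\kappa s}. \tag{5.2}
\end{equation}
Moreover $Z(s)\to Z_m$ in every Sobolev space. In particular $(T-t)^{1/3}\|n(t)\|_2$ tends to $\|N_m\|_2>0$, and the solution blows up at time $T$.

(3) There exist real functions $\varphi_j$ such that
\begin{equation}
w(s)\equiv U(s)-\sum_{j\ge0}\sqrt{m_j}\,e^{i\varphi_j(s)}\psi_j(N_m)\to0\quad\hbox{in }\dot H^1\cap L^\infty . \tag{5.3}
\end{equation}
For each $j$ with $m_j>0$, $(T-t)^{1/3}\varphi_j$ tends to $3|E_j(N_m)|$.}

\st{Proof.} We take the solution given by Proposition 4.1. Part (1) follows from Lemma 4.2. The estimates (5.2) follow from (4.14), (4.8), (4.5) and (3.10). They imply convergence in $L^2$ by dominated convergence, and then in all Sobolev spaces by Lemma 4.1. This proves Part (2).

We turn to Part (3). Let $\varphi_j$ be the argument of $a_j=\langle\psi_j(N(s)),U(s)\rangle$, chosen continuous for large $s$ if $m_j>0$. Computing in the original variables, with the estimates in the proof of Lemma 4.2, we find
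$$\partial_ta_j=-i\lambda^{-2}E_j(N(s))\,a_j+O\big(e^{Cj}(T-t)^{-1}\big).$$
This gives the stated behaviour of $\varphi_j$.

From now on $H$, $E_j$, $\psi_j$, $\rho$ refer to $(N_m,m)$. The energy $\mathcal E(s)=\langle U,H_{N(s)}U\rangle$ is bounded and satisfies
$$(\partial_s+2)\mathcal E=\int M|U|^2=\int M_m\rho+\int M_mg+o(1),$$
by (5.2) and Lemmas 3.2 and 4.2. The virial identity reads $\int M_m\psi_j^2=2E_j$, so that $\int M_m\rho=2\sum m_jE_j$. Both $M_m$ and $\Lambda M_m=\frac94\Delta\rho-\frac72M_m$ are $O(\jp r^{-2})$. We apply (4.7) for each $y$ with $\chi(s)=e^{5(s-s_1)}M_m(e^{s-s_1}y)$ and integrate over $y$. Since $\jp r^{-2}r^{-2}$ is integrable in $\R^3$, we obtain
$$\int_{s_1-1}^{s_1}e^{2(s-s_1)}\int M_m\,g(s)\,dy\,ds\to0\qquad(s_1\to\infty).$$
Therefore $\mathcal E(s)$, and with it $\langle U,HU\rangle$, tends to $\sum m_jE_j$.

Let $b_j=\langle\psi_j,U\rangle$. Then $b_j-\sqrt{m_j}e^{i\varphi_j}\to0$ for each $j$. Since $\sum|E_j|<\infty$,
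$$\langle w,|H|w\rangle=\sum_j|E_j|\,\big|b_j-\sqrt{m_j}e^{i\varphi_j}\big|^2+\langle U,HU\rangle-\sum_jE_j|b_j|^2\to0 .$$
Since zero is not an eigenvalue of $H$, it follows that $w$ tends to zero weakly in $L^2$. Now $w$ is radial and bounded in $H^2$, so that by compactness it tends to zero in $L^\infty$. Finally $\|\nabla w\|_2^2=\langle w,Hw\rangle-\int N_m|w|^2\to0$. \qed

We finally show that the one level profile is not asymptotically stable.

\st{Proposition 5.2.} {\it (1) Let $J\ge1$ and $h=(i\alpha\sum_{j=1}^J\psi_j(N_*),0,0)$. For all small $\alpha>0$ and all $T$ small enough depending on $\alpha$, the solution in Proposition 5.1 has $m_j>0$ for $0\le j\le J$. Its limit $N_m$ is not the potential of any one level profile.

(2) Let $\mathcal G$ be any finite dimensional subspace of $\mathcal H$. There exists $h\in\mathcal H$ with the following property, for all small $\alpha>0$ and all $T$ small enough depending on $\alpha$. If $f\in\mathcal G$, if $|f|\le\alpha^{2/3}$, and if the solution with perturbation $\alpha h+f$ satisfies (4.2) for all $s\ge0$, then it does not converge to a one level profile. Here convergence is meant in $L^\infty$ for $N$, and weakly in $L^2$ up to a time dependent phase for $U$.}

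\st{Proof.} \underline{Part (1)}. Since $P$ and the $\psi_j$ are real,
$$m_j(0)\ge|\langle\psi_j(N(0)),{\rm Im}\,U(0)\rangle|^2\ge\alpha^2/2\qquad(1\le j\le J)$$
for $\eta$ small. By (5.1), $m_j>0$ for $0\le j\le J$ if $T$ is small.

Suppose that $(\tilde P,N_m)$ solves (1.6). Then $\tilde P^2-\rho(N_m,m)$ is harmonic and tends to zero at infinity, so that it vanishes. Since $m_0>0$, $\tilde P$ has no zero and is a multiple of $\psi_0$. It follows that $|\psi_1|\le C\psi_0$. This is impossible, because $\psi_j$ has the exponential decay rate $|E_j|^{1/2}$ and $|E_1|<|E_0|$.

\underline{Part (2)}. Let $J$ exceed the real dimension of $\mathcal G$, and let $\pi(N)$ be the projection on the span of $\psi_1(N),\dots,\psi_J(N)$. We choose a real unit vector $\psi$ in the range of $\pi(N_*)$, orthogonal to ${\rm Im}\,f_0$ for all $f\in\mathcal G$, and we take $h=(i\psi,0,0)$. Then
$$\|\pi(N(0))U(0)\|_2\ge\|\pi(N_*)\,{\rm Im}\,U(0)\|_2-C(J)\,|f|\,\|{\rm Im}\,U(0)\|_2\ge\alpha-C(J)\alpha^{4/3}.$$
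By Lemma 4.2, both $m_0(s)$ and $m_1(s)+\dots+m_J(s)$ remain bounded away from zero. On the other hand, convergence to a one level profile would imply, by (3.2) and perturbation theory, that $m_j(s)\to0$ for all $j$ but at most one. \qed

The perturbations in Proposition 5.2 lie in fixed finite dimensional spaces of smooth functions. They are therefore small in every Sobolev norm, and no choice of regularity restores the asymptotic stability of the one level profile. Allowing non radial perturbations does not restore it either.

We close with the limitations of the positive result. We have not computed the dimension of $F$. One direction is the price paid for prescribing $T$. Whether there are others is a spectral question on $L$, which Lemma 2.2 answers only at the spectral point zero. We therefore do not claim that an open set of data collapses with these profiles. Radial symmetry is used in an essential way in Proposition 5.1, through (2.1) and the simplicity of the eigenvalues. Without it, the cavity also has degenerate levels of angular momentum one, which the present argument does not cover.

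\begin{thebibliography}{99}

\bibitem{BC} J. Bourgain, J. Colliander, On wellposedness of the Zakharov system, Internat. Math. Res. Notices (1996), 515--546.

\bibitem{CCS} Y. Cher, M. Czubak, C. Sulem, Blowing up solutions to the Zakharov system for Langmuir waves, arXiv:1907.00926.

\bibitem{EN} K.-J. Engel, R. Nagel, One-Parameter Semigroups for Linear Evolution Equations, Springer, 2000.

\bibitem{GLM} T.-E. Ghoul, J. Liu, N. Masmoudi, Asymptotic stability of self-similar blow-up for the two-dimensional Zakharov system, arXiv:2611.16731.

\bibitem{GTV} J. Ginibre, Y. Tsutsumi, G. Velo, On the Cauchy problem for the Zakharov system, J. Funct. Anal. 151 (1997), 384--436.

\bibitem{GV} J. Ginibre, G. Velo, Long range scattering and modified wave operators for the Wave-Schr\"odinger system III, preprint LPT Orsay 05-12 (2005).

\bibitem{GM} L. Glangetas, F. Merle, Existence of self-similar blow-up solutions for Zakharov equation in dimension two I, Comm. Math. Phys. 160 (1994), 173--215.

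\bibitem{He} H. Hennion, Sur un th\'eor\`eme spectral et son application aux noyaux lipchitziens, Proc. Amer. Math. Soc. 118 (1993), 627--634.

\bibitem{Ka} T. Kato, On the adiabatic theorem of quantum mechanics, J. Phys. Soc. Japan 5 (1950), 435--439.

\bibitem{KiS} W. Kirsch, B. Simon, Corrections to the classical behavior of the number of bound states of Schr\"odinger operators, Ann. Physics 183 (1988), 122--130.

\bibitem{KS} J. Krieger, T. Schmid, Finite time blow up for the energy critical Zakharov system I, II, arXiv:2407.19971, arXiv:2407.19972.

\bibitem{LPSSW} M. Landman, G. Papanicolaou, C. Sulem, P.-L. Sulem, X. P. Wang, Stability of isotropic self-similar dynamics for scalar-wave collapse, Phys. Rev. A 46 (1992), 7869--7876.

\bibitem{Li} J. Liu, Finite-time blow-up for radial negative-energy solutions of the Zakharov system in two and three dimensions, arXiv:2611.38976.

\bibitem{Ma} V. Masselin, Existence of a solution for a system related to the singularity for the 3D Zakharov system, Adv. Differential Equations 6 (2001), 1153--1172.

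\bibitem{Me} F. Merle, Blow-up results of viriel type for Zakharov equations, Comm. Math. Phys. 175 (1996), 433--455.

\bibitem{MRRS} F. Merle, P. Rapha\"el, I. Rodnianski, J. Szeftel, On blow up for the energy super critical defocusing nonlinear Schr\"odinger equations, Invent. Math. 227 (2022), 247--413.

\bibitem{OT} T. Ozawa, Y. Tsutsumi, Existence and smoothing effect of solutions for the Zakharov equations, Publ. RIMS 28 (1992), 329--361.

\bibitem{Ro} P. A. Robinson, Nonlinear wave collapse and strong turbulence, Rev. Mod. Phys. 69 (1997), 507--573.

\bibitem{Y} Y. Yin, Smooth asymptotically self-similar blow up for the scalar Zakharov system in dimension 3, arXiv:2611.12052.

\bibitem{Z} V. E. Zakharov, Collapse of Langmuir waves, Sov. Phys. JETP 35 (1972), 908--914.

\bibitem{ZS} V. E. Zakharov, L. N. Shur, Self-similar regimes of wave collapse, Sov. Phys. JETP 54 (1981), 1064--1070.

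\end{thebibliography}

\end{document}
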